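\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\e}{{\rm e}}
\newcommand{\ba}{\mathbf a}

\begin{document}

\title{On the local sum conjecture in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If the lowest or the highest degree part of a polynomial has degree $d$ and Birch rank $b$, its local exponential sums modulo $p^s$ are expected to decay with exponent $b/d$, uniformly in $p$. This is open for $b>d$. We obtain the asymptotically optimal exponent $(1-o(1))b/d$ when $d<b\le d^{1+o(1)}$, and every exponent below $2b/(3d-1)$ whenever $b>d\ge4$. In the highest degree case the same bounds hold for complete sums. The previous general exponent was $\max(1,b/(2d-2))$.
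\end{abstract}

\maketitle

\section{Introduction}

Given $\phi\in\Z[X_1,\ldots,X_n]$ with a critical point at the origin, form the local and complete exponential sums
\[
S_0(\phi,p^s)=\frac1{p^{sn}}\sum_{\substack{x\in[\Z/p^s\Z]^n\\ x\equiv0 \ ({\rm mod}\ p)}}e^{2\pi i\phi(x)/p^s},\qquad
S(\phi,p^s)=\frac1{p^{sn}}\sum_{x\in[\Z/p^s\Z]^n}e^{2\pi i\phi(x)/p^s}.
\]
The {\it local sum conjecture} of Denef and Sperber \cite{DS} predicts that
\begin{equation}\label{DS}
|S_0(\phi,p^s)|\ \le\ C s^{n-1}p^{-\sigma_c s}
\end{equation}
for all $s\ge1$ and all primes outside a finite set. Here $\sigma_c$ is the complex oscillation index of $\phi$ at $0$ (see \cite{AGV}) and $C$ depends only on $\phi$. The corresponding problem for $S$ was posed by Igusa \cite{Igusa}.

For polynomials which are nondegenerate with respect to their Newton diagram, see \cite{DS,Cluckers,CaN}. Fraser and Wright \cite{FW} gave an elementary proof of \eqref{DS} for all polynomials in two variables, with a refined power of $s$. Cluckers, Musta\c t\u a and Nguyen \cite{CMN} proved \eqref{DS} in every dimension with the log canonical threshold in place of $\sigma_c$. This threshold is at most $1$. It is the optimal exponent for non-rational singularities, which include all singularities of plane curves, but for rational singularities one expects an exponent larger than $1$. The optimal exponent has been reached in three variables by Nguyen and Veys \cite{NV}, and for special families, most recently a class of weighted homogeneous isolated singularities \cite{NY}. In general the rational case is open.

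A test case in arbitrary dimension comes from the {\it Birch rank} of a form $\phi_d$ of degree $d$, the codimension $b$ of $\{\nabla\phi_d=0\}$ in $\mathbb C^n$. Suppose that $\phi_d$ is the homogeneous part of $\phi$ of lowest degree, or that of highest degree. The semicontinuity results of Musta\c t\u a and Popa \cite{MP} then suggest an exponent of at least $b/d$. For complete sums and the part of highest degree, this is a conjecture of Cluckers and Nguyen \cite{CN}. When $b\le d$ it follows from \cite{CMN}, which gives only the exponent $1$ when $b>d$. The best general bound beyond this is due to Nguyen \cite{N}, who obtained the exponent $b/(2d-2)$ for both $S$ and $S_0$ when $\phi_d$ is the part of highest degree.\footnote{If the constant may depend on $p$, any exponent below the log canonical threshold of the ideal $(\phi-\phi(0))+(\nabla\phi)^2$ is also available for $S_0$; see \cite{CKM,N}. For a nonsingular form with $n\ge d$ this threshold is $(n+d-2)/(2d-2)$.}

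For $b\ge3$ and $d\ge4$ set
\[
\varepsilon(b,d)=A\,\frac{\log(2+b/d)+\log\log b}{\log b},\qquad
\sigma(b,d)=\max\Bigl(\bigl(1-\varepsilon(b,d)\bigr)\frac bd,\ \frac{2b}{3d-1}\Bigr),
\]
where $A$ is an absolute constant, fixed in Section \ref{proof-basic}.

\begin{theorem}\label{main}
Let $\phi\in\Z[X_1,\ldots,X_n]$ and let $\phi_d$ be its nonzero homogeneous part of lowest degree, or that of highest degree. Suppose that $\phi_d$ has degree $d\ge4$ and Birch rank $b\ge3$. For every $\sigma<\sigma(b,d)$ there are a constant $C$ and a finite set of primes $\mathcal P$ such that
\begin{equation}\label{main-est}
|S_0(\phi,p^s)|\ \le\ Cp^{-\sigma s}
\end{equation}
for all $p\notin\mathcal P$ and $s\ge1$. If $\phi_d$ is the part of highest degree, then $S(\phi,p^s)$ satisfies the same bound.
\end{theorem}

No exponent larger than $b/d$ is possible. Indeed, for $\phi=x_1^d+\cdots+x_b^d$, $p\nmid d$ and $d\,|\,s$ we have $S=p^{-bs/d}$ and $S_0=p^{b-n}p^{-bs/d}$. On the other hand $\varepsilon(b,d)\to0$ as $d\to\infty$ with $d\le b\le d^{1+o(1)}$, so in this range Theorem \ref{main} is asymptotically sharp. For example, an exponent larger than $2$, which is what Igusa required, now holds for
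\[
b\ \ge\ \Bigl(2+O\Bigl(\frac{\log\log d}{\log d}\Bigr)\Bigr)d,
\]
and also for $b\ge3d$. The condition $b>2d$ is necessary, and the previous sufficient condition was $b>4d-4$. The second term in $\sigma(b,d)$ exceeds Nguyen's exponent for every $b$ and every $d\ge4$.

We do not prove \eqref{DS} in full, nor do we reach the exact exponent $b/d$. When $d$ is fixed and $b$ is large, we obtain only the second term in $\sigma(b,d)$.

Theorem \ref{main} follows from a bound in terms of the Milnor number, Theorem \ref{basic}, which is uniform in the coefficients of the phase. The starting point is that an oscillatory integral receives contributions from only boundedly many values of its phase. This principle underlies the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ} over the reals, and a $p$-adic form of it appears in \cite{ChN}. Used once, it gives a sublevel set bound and hence an exponent of at most $1$. We use it repeatedly, on slices of growing dimension. Each new direction gains a power of $p^s$, except on a set where $\nabla\phi$ is close to a combination of the gradients of a few derivatives of $\phi$. This dichotomy is in the spirit of the relation between bias and rank found by Green and Tao \cite{GT}.

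We bound the exceptional set by the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}. The result is a $p$-adic version, with parameters, of an inequality of de Fernex, Ein and Musta\c t\u a \cite{dFEM} between multiplicity and log canonical threshold. The number of parameters must be small compared with $b$, and this is what limits the range in which our bound is sharp.

\subsection*{Notation}
From Section \ref{proof-basic} on, the constants implied by $\lesssim$ and $O(\cdot)$ depend only on the quantities $n,d,D,\sigma$ in Theorem \ref{basic}, and $p$ is large in terms of these. We write $u_+=\max(u,0)$ and $\mathbb N=\{0,1,2,\ldots\}$.

\section{Outline of the paper}

Section \ref{defs} expresses $S_0$ as a $p$-adic integral and collects three lemmas, along with the one result we need from uniform $p$-adic integration. In Section \ref{reduction} we state the bound in terms of the Milnor number and deduce Theorem \ref{main} from it. That bound is proved in Section \ref{proof-basic} from two propositions. The first is the dichotomy described above, and is proved in Section \ref{proof-thin}. The second is the estimate for the exceptional set, and is proved in Section \ref{determinant}.

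\section{Definitions and preliminaries}\label{defs}

\subsection*{The local sum as an oscillatory integral}
We use $|\cdot|$ for the $p$-adic absolute value, for the maximum norm on $\Qp^n$, for the complex modulus, and for Haar measure normalised by $|\Zp^n|=1$. Let $\e$ be the standard character of $\Qp$, so that $\e(a/p^s)=e^{2\pi ia/p^s}$ for $a\in\Z$, and put $B=(p\Zp)^n$. Then
\[
S_0(f,p^s)=\int_B\e(p^{-s}f(x))\,dx,\qquad S(f,p^s)=\int_{\Zp^n}\e(p^{-s}f(x))\,dx,
\]
and we take these as definitions for $f\in\Zp[X_1,\ldots,X_n]$. The trivial bound is $|S_0|\le p^{-n}$.

\subsection*{The Milnor number}
If $\bar f$ is the reduction of $f$ modulo $p$, we set
\[
\mu(f)=\dim_{\mathbb F_p}\mathbb F_p[[X_1,\ldots,X_n]]/(\partial_1\bar f,\ldots,\partial_n\bar f).
\]
If $\mu(f)=0$ and $s\ge2$, then $S_0(f,p^s)=0$, since the integral vanishes on each coset of $p^{s-1}\Zp^n$ in $B$.

\subsection*{Logarithmic derivatives}

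\begin{lemma}\label{logder}
Let $g\in\Qp[Y]$ have degree at most $D$ and let $\rho>0$. The set of $y\in\Qp$ with $g'(y)\ne0$ and $|g(y)|\le\rho|g'(y)|$ is covered by $D$ closed balls of radius $\rho$. In particular its measure is at most $D\rho$.
\end{lemma}

\begin{proof}
We have $g'(y)/g(y)=\sum(y-\xi)^{-1}$, summed over the roots $\xi$ of $g$ in an algebraic closure of $\Qp$. So every point of the set lies within distance $\rho$ of a root.
\end{proof}

\subsection*{Truncated oscillatory integrals}
Fix $t,m\ge1$ and let $\mathcal V$ be the space of polynomials $P(z)=\sum_{|\alpha|<m}P_\alpha z^\alpha$ in $t$ variables over $\Qp$. For a polynomial function $Q$ on $\mathcal V$ write $\partial_\alpha Q=\partial Q/\partial P_\alpha$, so that $\partial_0$ differentiates with respect to the constant term. Put
\[
\nu(P)=|\{z\in\Zp^t:P(z)\in\Zp\}|.
\]

\begin{theorem}[Pas, Cluckers--Loeser]\label{Pas}
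There is an integer $D_0=D_0(t,m)$ with the following property. For each prime $p>D_0$ there are at most $D_0$ polynomials $R_i$ on $\mathcal V$, of degree at most $D_0$, such that $\nu(P')=\nu(P)$ whenever $R_i(P')\in(1+p\Zp)R_i(P)$ for all $i$.
\end{theorem}

This combines two standard results. The function $\nu$ gives the fibre volumes of a set definable in the Denef--Pas language, so for large $p$ it is the specialisation of a single motivic constructible function; see \cite[Section 9]{CL} or \cite[Section 4]{CGH}. Such a function is built from finitely many formulas. By the quantifier elimination theorem of Pas \cite{Pas}, these involve $P$ only through the valuations and angular components of finitely many polynomials.

Define $\omega(y)=\e(y)$ for $|y|\le p$ and $\omega(y)=0$ otherwise. Note that $\omega$ is $\Zp$-periodic. For $P\in\mathcal V$ set
\[
\Omega(P)=\int_{\Zp^t}\omega(P(z))\,dz.
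\]
Let $\mathcal Q$ be the family of polynomials $\partial_0^jR_i$, $0\le j\le D_0$. Its size and the degrees of its members are bounded in terms of $t$ and $m$.

\begin{lemma}\label{singular}
If $p>D_0$ and $\Omega(P)\ne0$, then some $Q\in\mathcal Q$ satisfies
\begin{equation}\label{Q}
\partial_0Q(P)\ne0\quad\text{and}\quad|Q(P)|\le p\,|\partial_0Q(P)|.
\end{equation}
\end{lemma}

\begin{proof}
Otherwise $|\partial_0Q(P)|\le p^{-2}|Q(P)|$ for all $Q\in\mathcal Q$, and so $|\partial_0^jR_i(P)|\le p^{-2j}|R_i(P)|$ for all $i$ and $j$. As $p>\deg R_i$, Taylor's formula gives $R_i(P+y)\in(1+p\Zp)R_i(P)$ for every constant $y$ with $|y|\le p$. Hence $\nu(P+y)=\nu(P)$ for these $y$, and
\[
\Omega(P)=\sum_{a=0}^{p-1}\e(a/p)\,\nu(P-a/p)=0.\qedhere
\]
\end{proof}

\subsection*{Profiles}
Let $E\subset\Zp^n$ be a finite union of balls. For $0<\rho\le1$ let $E[\rho]$ be the set of $x'\in\Zp^{n-1}$ whose fibre $\{x_1:(x_1,x')\in E\}$ has measure at least $\rho$. We call $(\rho_1,\ldots,\rho_n)$ a {\it profile} of $E$ if $E[\rho_1][\rho_2]\cdots[\rho_n]$, a subset of the one point space, is nonempty. In that case Fubini's theorem shows that, for each $t$, some fibre of $E$ obtained by fixing $x_{t+1},\ldots,x_n$ has measure at least $\rho_1\cdots\rho_t$.

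\begin{lemma}\label{profile}
For $0<\kappa<1$, every nonempty $E$ has a profile with
\[
|E|\le2\kappa^{-n}(\rho_1\cdots\rho_n)^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
Let $\pi(E)$ be the supremum of $\rho_1\cdots\rho_n$ over all profiles, with $\pi(\emptyset)=0$. We show that $|E|\le\kappa^{-n}\pi(E)^{1-\kappa}$, which is clear for $n=0$. Since $\rho\,\pi(E[\rho])\le\pi(E)$, induction gives
\[
|E|=\int_0^1|E[\rho]|\,d\rho\le\kappa^{1-n}\int_0^1\bigl(\pi(E)/\rho\bigr)^{1-\kappa}d\rho=\kappa^{-n}\pi(E)^{1-\kappa}.\qedhere
\]
\end{proof}

\section{A reduction of Theorem \ref{main} to a stable bound for $S_0(f,p^s)$}\label{reduction}

Apart from a bound on the degree, the hypothesis of the next theorem concerns only the reduction of $f$ modulo $p$. The estimate is therefore stable under perturbations of the phase, and this allows us to freeze variables.

\begin{theorem}\label{basic}
Let $n\ge3$, $d\ge4$, $D\ge1$ and $\sigma<\sigma(n,d)$. There are $C$ and $p_0$, depending only on $n,d,D,\sigma$, such that
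\[
|S_0(f,p^s)|\le Cp^{-\sigma s}
\]
for all $p\ge p_0$, all $s\ge1$ and all $f\in\Zp[X_1,\ldots,X_n]$ with $\deg f\le D$ and $\mu(f)\le(d-1)^n$.
\end{theorem}

Let us deduce Theorem \ref{main}. A generic subspace of dimension $b$ meets $\{\nabla\phi_d=0\}$ only at the origin, and by Bertini's theorem $\phi_d$ restricts to a nonsingular form on it. A matrix in ${\rm GL}_n(\mathbb Q)$ lies in ${\rm GL}_n(\Zp)$ for large $p$, and then the corresponding change of variables preserves $S_0$ and $S$. So we may write the variables as $(x,y)\in\Zp^b\times\Zp^{n-b}$ and assume that $F(x)=\phi_d(x,0)$ is nonsingular. For large $p$ the forms $\partial_i\bar F$ have no common zero other than the origin over $\overline{\mathbb F}_p$.

Suppose first that $\phi_d$ is the part of lowest degree. Fix $y\equiv0$ mod $p$ and put $f(x)=\phi(x,y)$. The initial forms of the $\partial_i\bar f$ are the $\partial_i\bar F$, a regular sequence of forms of degree $d-1$, so $\mu(f)=(d-1)^b$. We apply Theorem \ref{basic} in $b$ variables and integrate in $y$ to obtain \eqref{main-est}.

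Now suppose that $\phi_d$ is the part of highest degree. Fix any $y\in\Zp^{n-b}$, and put $f_u(x)=\phi(u+x,y)$ for $u\in\{0,\ldots,p-1\}^b$. The equations $\nabla_x\phi(x,y)\equiv0$ mod $p$ have no solution at infinity, so $\sum_u\mu(f_u)\le(d-1)^b$ by B\'ezout's theorem. Taking $u=0$ gives \eqref{main-est} as before. For the complete sum, write
\[
S(\phi(\cdot,y),p^s)=\sum_uS_0(f_u,p^s).
\]
When $s\ge2$ at most $(d-1)^b$ terms are nonzero, and Theorem \ref{basic} applies to each. When $s=1$ and $p\nmid d$, Deligne's theorem for polynomials with nonsingular leading form \cite[Th\'eor\`eme 8.4]{Deligne} bounds the left side by $(d-1)^bp^{-b/2}$. This suffices since $\sigma<b/d$. Integrating in $y$ completes the deduction.

\section{Proof of Theorem \ref{basic}}\label{proof-basic}

Let $f$ be as in Theorem \ref{basic}. We first state the two propositions on which the proof rests. Given $k\ge1$ and directions $\ba=(a_1,\ldots,a_t)$ with $a_i\in\Zp^n$, define for $x\in B$
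\[
T_\ba(x)=\Bigl|\int_{\Zp^t}\omega\bigl(p^{-s}f(x+p^k(z_1a_1+\cdots+z_ta_t))\bigr)\,dz\Bigr|.
\]
Let $f_\alpha\in\Zp[X]$ be the coefficient of $z^\alpha$ in $f(X+z_1a_1+\cdots+z_ta_t)$.

\begin{proposition}\label{thin}
Let $k\ge2$ and $2k<s\le mk$. Let $E_\ba$ be the set of $x\in B$ for which there exist $\tau_\alpha\in p^{k-1}\Zp$ with
\[
\nabla f(x)+\sum_{1\le|\alpha|<m}\tau_\alpha\nabla f_\alpha(x)\equiv0\mod p^{s-2k},
\]
and let $V_\ba=\{x\in B\setminus E_\ba:T_\ba(x)\ne0\}$. If $p$ is large in terms of $t$ and $m$, then every ball $B'\subset B$ of radius $\rho\in p^{\Z}$ satisfies
\[
|V_\ba\cap B'|\le C_{n,D,t,m}\ p^{-2k}\rho^{-1}|B'|.
\]
\end{proposition}

\begin{proposition}\label{sublevel}
Let $j,l,L,N\ge1$ and $M\ge0$ be integers with $l\le Lj$. Let $0<\kappa<1$ and suppose that $p^\kappa>N/\kappa$. Let $g_1,\ldots,g_M\in\Zp[X]$, and let $E\subset B$ be a finite union of balls such that for each $x\in E$ there is $\tau\in(p^j\Zp)^M$ with
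\[
\nabla f(x)+\tau_1\nabla g_1(x)+\cdots+\tau_M\nabla g_M(x)\equiv0\mod p^l.
\]
If $(\rho_1,\ldots,\rho_n)$ is a profile of $E$ and $w_i=\kappa l-\log_p\rho_i$, then
\begin{equation}\label{product}
(w_1\cdots w_n)^{1/n}\ \ge\ \frac l{d-1}\cdot\frac N{N+n}\cdot(LN)^{-M/n}.
\end{equation}
\end{proposition}

We treat the two terms in $\sigma(n,d)$ separately, beginning with the first.

\subsection*{The choice of parameters}
Put
\[
\lambda=\lceil n/d\rceil,\qquad m=\Bigl\lfloor\frac{\log n}{2\log(9\lambda\log n)}\Bigr\rfloor,\qquad K=2\lambda m^2.
\]
Since $m\le\log n$, there is an absolute integer $m_0\ge12$ such that $m\ge m_0$ implies
\begin{equation}\label{m0}
\frac n{n+1}\,(2mn^2)^{-1/\sqrt n}\ \ge\ 1-\frac1{\log n}\ \ge\ 1-\frac1m.
\end{equation}
We take $A=10m_0$. From $\log(9\lambda\log n)\le5(\log(2+n/d)+\log\log n)$ we get $\varepsilon(n,d)\ge m_0/(m+1)$. If $m<m_0$, then $\varepsilon(n,d)\ge1$ and the first term requires no proof. So we assume $m\ge m_0$. Then $\varepsilon(n,d)\ge6/m$, and it is enough to prove
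\begin{equation}\label{goal}
|S_0(f,p^s)|\lesssim p^{-(1-6/m)ns/d}.
\end{equation}

By the choice of $m$,
\begin{equation}\label{count}
\binom{K+m}m\le\bigl(3(2\lambda m+1)\bigr)^m\le(9\lambda m)^m\le\sqrt n.
\end{equation}
In particular $d\ge n/\lambda>m$. The trivial bound gives \eqref{goal} for $s\le d$, so we may assume $s>m$. Set $k=\lceil s/m\rceil$ and $l=s-2k$. Then
\[
2\le k\le2s/m,\qquad(1-4/m)s\le l\le2m(k-1),
\]
and Proposition \ref{thin} is applicable.

\subsection*{Localising the values of the phase}
Splitting $B$ according to the residue of $f$ modulo $p^{s-1}$, we have
\[
S_0(f,p^s)=\sum_{0\le c<p^{s-1}}\e(cp^{-s})\int_B\omega\bigl(p^{-s}(f(x)-c)\bigr)\,dx.
\]
The integral equals $p^{-n}\Omega(P-cp^{-s})$, where $P(z)=p^{-s}f(pz)$. Apply Lemma \ref{singular} to polynomials of degree at most $D$ in $n$ variables, and then Lemma \ref{logder} to each $y\mapsto Q(P+y)$. This shows that $\{y:\Omega(P+y)\ne0\}$ is covered by $O(1)$ balls of radius $p$. The points $-cp^{-s}$ lie in different such balls, so only $O(1)$ terms are nonzero.

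Subtracting a constant from $f$ does not affect our hypotheses. It therefore suffices to prove the bound \eqref{goal} for
\[
I=\int_B\omega(p^{-s}f(x))\,dx.
\]

\subsection*{The exceptional sets}
We claim that for any $\ba$ consisting of $t\le K$ directions,
\begin{equation}\label{E-bound}
|E_\ba|\lesssim\delta:=p^{-(1-5/m)ns/d}.
\end{equation}
The set $E_\ba$ is a union of cosets of $p^l\Zp^n$. If it is nonempty, take a profile as in Lemma \ref{profile}, and apply Proposition \ref{sublevel} with $j=k-1$, $L=2m$ and $N=n^2$. By \eqref{count} the number $M$ of polynomials $f_\alpha$ involved is at most $\sqrt n$. So \eqref{product}, \eqref{m0} and the arithmetic-geometric mean inequality give $\sum w_i\ge(1-1/m)nl/(d-1)$. Hence
\[
|E_\ba|\le2\kappa^{-n}p^{-(1-\kappa)(\sum w_i-n\kappa l)}\lesssim p^{-(1-1/m)nl/d}
\]
once $\kappa$ is fixed sufficiently small in terms of $d$. Since $l\ge(1-4/m)s$, this proves \eqref{E-bound}.

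\subsection*{Adding one direction at a time}
Let $r=1+1/m$, and let $J_t$ be the infimum of $\int_BT_\ba^r$ over all $t$-tuples $\ba$. Translation invariance and H\"older's inequality give $|I|\le\int_BT_\ba\le(\int_BT_\ba^r)^{1/r}$, so $|I|^r\le J_t$ for every $t$. We will show that
\begin{equation}\label{recursion}
J_{t+1}\lesssim\delta+p^{-k/(2m)}J_t,\qquad1\le t\le K.
\end{equation}

Fix a $t$-tuple $\ba$. For $a\in\Zp^n$ let
\[
\mathcal A_ag(x)=\int_{\Zp}g(x+p^kya)\,dy.
\]
This operator averages over a subgroup of $B$. It is thus a self-adjoint projection and a contraction on $L^r(B)$. By Fubini's theorem, $T_{(\ba,a)}\le\mathcal A_aT_\ba$. Write $V=V_\ba$ and $g=T_\ba\mathbf 1_V$, so that $T_\ba\le\mathbf 1_{E_\ba}+g$. H\"older's inequality gives $(\mathcal A_ag)^r\le\mathcal A_a(g^r)\,(\mathcal A_a\mathbf 1_V)^{1/m}$, and the last factor is fixed by $\mathcal A_a$. Therefore
\begin{equation}\label{step}
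\int_BT_{(\ba,a)}^r\ \lesssim\ |E_\ba|+\int_Bg^r\,(\mathcal A_a\mathbf 1_V)^{1/m}.
\end{equation}

We now average over $a$. For fixed $x$ and $y\ne0$, the point $x+p^kya$ is uniformly distributed in the ball of radius $p^{-k}|y|$ about $x$. By Proposition \ref{thin},
\[
\int_{\Zp^n}\mathcal A_a\mathbf 1_V(x)\,da\lesssim\int_{\Zp}\min\bigl(1,p^{-k}|y|^{-1}\bigr)\,dy\le p^{-k/2}\int_{\Zp}|y|^{-1/2}dy\le2p^{-k/2}.
\]
By concavity, the average of $(\mathcal A_a\mathbf 1_V(x))^{1/m}$ over $a$ is $O(p^{-k/(2m)})$, uniformly in $x$. Together with \eqref{step} and \eqref{E-bound}, this proves \eqref{recursion}.

Since $J_1\le1$ and $K$ depends only on $n$ and $d$, iterating \eqref{recursion} yields
\[
|I|^r\le J_{K+1}\lesssim\delta+p^{-Kk/(2m)}\lesssim\delta,
\]
because $Kk/(2m)=\lambda mk\ge ns/d$. As $(1-5/m)/r\ge1-6/m$, we obtain \eqref{goal}.

\subsection*{The exponent $2n/(3d-1)$}
Here we work on balls where the phase is quadratic, and no condition on $m$ is needed. The case $s=1$ is trivial. For $s\ge2$ we now put $k=\lceil s/3\rceil$ and $l=s-k$, so that $k\le l\le2k$ and $3l+2\ge2s$. Let
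\[
Z=\{x\in B:\nabla f(x)\equiv0\bmod p^l\}.
\]
For $a\in p^k\Zp^n$ we have $f(x+a)-f(x-a)\equiv2a\cdot\nabla f(x)$ mod $p^s$. As $p$ is odd, every ball $B'\subset B$ of radius $p^{-k}$ satisfies
\[
\Bigl|\int_{B'}\e(p^{-s}f(x))\,dx\Bigr|^2=\int_{B'}\int_{p^k\Zp^n}\e(2p^{-s}a\cdot\nabla f(x))\,da\,dx=|B'|\,|B'\cap Z|.
\]
Let $H$ be the Hessian matrix of $f$. If $x\in B'\cap Z$ and $z\in\Zp^n$, then $x+p^kz\in Z$ exactly when $H(x)z\equiv0$ mod $p^{l-k}$. By the Smith normal form, $|B'\cap Z|=p^{-u(x)}|B'|$, where
\[
p^{u(x)}=\max\ p^{t(l-k)}|\Delta(x)|.
\]
The maximum is over all $t\times t$ minors $\Delta$ of $H$ with $0\le t\le n$, the empty minor being $1$. Summing over the balls $B'$ gives
\begin{equation}\label{gauss}
|S_0(f,p^s)|\le\int_Zp^{u(x)/2}\,dx.
\end{equation}

Since $0\le u(x)\le ns$, we can cover $Z$ by $O(s)$ nonempty sets $E\subset Z$, each a finite union of balls, on which $u(x)=u$ is constant and the maximum is attained at a fixed $t\times t$ minor $\Delta$. Fix such an $E$, and order the variables so that the columns of $\Delta$ correspond to $x_1,\ldots,x_t$.

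Freeze $x_{t+1},\ldots,x_n$. The $t$ partial derivatives of $f$ corresponding to the rows of $\Delta$ map the fibre of $E$ into $(p^l\Zp)^t$, with Jacobian of absolute value $p^{u-t(l-k)}$. By B\'ezout's theorem this map is at most $D^t$ to one. So each such fibre has measure at most $D^tp^{-tk-u}$.

Take a profile of $E$ as in Lemma \ref{profile}, and put $w_i=\kappa l-\log_p\rho_i$. Then $\rho_1\cdots\rho_t\le D^tp^{-tk-u}$. If $p^\kappa\ge D$, this gives $w_1+\cdots+w_t\ge tk+u$, and hence
\begin{equation}\label{u}
u\le\sum_{i=1}^n(w_i-k)_+.
\end{equation}
Proposition \ref{sublevel} with $M=0$ gives
\[
w_1\cdots w_n\ge w_0^n,\qquad\text{where}\quad w_0=\frac l{d-1}\cdot\frac N{N+n}.
\]
Since $d\ge4$, we have $k/2\ge l/4\ge w_0\log2$. The inequality $v\ge1+\log v$, applied to $v=w/w_0$ and to $v=w/(2w_0)$, now shows that
\[
w-\tfrac12(w-k)_+=\min\bigl(w,\tfrac12(w+k)\bigr)\ge w_0\bigl(1+\log(w/w_0)\bigr)
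\]
for all $w>0$. Summing over $w=w_1,\ldots,w_n$ and using \eqref{u}, we find that $\sum w_i-u/2\ge nw_0$. Thus
\[
p^{u/2}|E|\le2\kappa^{-n}\,p^{\kappa ns}\,p^{-(1-\kappa)(nw_0-n\kappa l)}.
\]

Given $\eta>0$, we fix $\kappa$ small and $N$ large. Then \eqref{gauss} gives
\[
|S_0(f,p^s)|\le C_\eta\,p^{\eta s-nl/(d-1)}
\]
for large $p$. Take the geometric mean of this bound and the trivial bound $p^{-n}$, with weights $(3d-3)/(3d-1)$ and $2/(3d-1)$. The result is
\[
|S_0(f,p^s)|\le C'_\eta\,p^{\eta s-n(3l+2)/(3d-1)}\le C'_\eta\,p^{\eta s-2ns/(3d-1)}.
\]
This gives every exponent below $2n/(3d-1)$, and Theorem \ref{basic} follows.

\section{Proof of Proposition \ref{thin}}\label{proof-thin}

We use the space $\mathcal V$ and the family $\mathcal Q$ attached to $t$ and $m$ in Section \ref{defs}. For $x\in B$ define $P_x\in\mathcal V$ by
\[
P_x(z)=p^{-s}\Bigl(f(x)+\sum_{1\le|\alpha|<m}p^{k|\alpha|}f_\alpha(x)z^\alpha\Bigr).
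\]
Let $\mathcal H\subset\mathcal V$ be the group of polynomials with coefficients in $\Zp$ and no constant term, with its Haar probability measure. Since $mk\ge s$, the Taylor terms omitted from $P_x$ have coefficients in $\Zp$. As $\omega$ is $\Zp$-periodic,
\begin{equation}\label{shift}
T_\ba(x)=|\Omega(P_x+h)|\quad\text{for every }h\in\mathcal H.
\end{equation}
The freedom to choose $h$ will give us control over the size of the multipliers $\tau_\alpha$.

For $Q\in\mathcal Q$ and $h\in\mathcal H$, the function $R(x)=Q(P_x+h)$ is a polynomial in $x$ of degree at most $DD_0$. Set
\[
W_{Q,h}=\{x\in B:\ \nabla R(x)\ne0,\ |R(x)|\le p^{-2k}|\nabla R(x)|\}.
\]
Split this set according to which partial derivative of $R$ is largest, and apply Lemma \ref{logder} in that variable. This gives
\begin{equation}\label{W}
|W_{Q,h}\cap B'|\le nDD_0\,p^{-2k}\rho^{-1}|B'|.
\end{equation}

Now fix $x\in V_\ba$. For $Q\in\mathcal Q$ and $\alpha\ne0$, Lemma \ref{logder} in the variable $h_\alpha$ shows that the set of $h$ with $|\partial_\alpha Q(P_x+h)|>|Q(P_x+h)|$ has measure at most $D_0/p$. So if $p$ is large, at least half of the $h\in\mathcal H$ satisfy
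\begin{equation}\label{good}
|\partial_\alpha Q(P_x+h)|\le|Q(P_x+h)|\quad\text{for all }Q\in\mathcal Q\text{ and }\alpha\ne0.
\end{equation}
Take such an $h$. By \eqref{shift} and Lemma \ref{singular}, some $Q\in\mathcal Q$ satisfies \eqref{Q} at $P_x+h$. Evaluating all derivatives of $Q$ at this point, the chain rule gives
\[
\nabla R(x)=p^{-s}\,\partial_0Q\cdot\Bigl(\nabla f(x)+\sum_{1\le|\alpha|<m}\tau_\alpha\nabla f_\alpha(x)\Bigr),\qquad\tau_\alpha=p^{k|\alpha|}\frac{\partial_\alpha Q}{\partial_0Q}.
\]
By \eqref{good} and \eqref{Q} we have $\tau_\alpha\in p^{k-1}\Zp$. Since $x\notin E_\ba$, the vector in brackets has norm at least $p^{2k+1-s}$. Hence $\nabla R(x)\ne0$ and
\[
|\nabla R(x)|\ge p^{2k+1}|\partial_0Q|\ge p^{2k}|R(x)|,
\]
that is, $x\in W_{Q,h}$. We have shown that
\[
\mathbf 1_{V_\ba}(x)\le2\sum_{Q\in\mathcal Q}\int_{\mathcal H}\mathbf 1_{W_{Q,h}}(x)\,dh.
\]
Integrating over $B'$ and using \eqref{W} proves the proposition.

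\section{The determinant method and the proof of Proposition \ref{sublevel}}\label{determinant}

Put $\Lambda=lN$ and $w=(w_1,\ldots,w_n)$. List the $\alpha\in\mathbb N^n$ with $w\cdot\alpha<\Lambda$ in increasing lexicographic order as $\alpha(1),\ldots,\alpha(U)$. For points $x(1),\ldots,x(U)\in E$ consider
\[
\Theta=\det\bigl(x(a)^{\alpha(c)}\bigr)_{1\le a,c\le U}.
\]
We will choose the points so that $\Theta$ is large, and then show that $\Theta$ is always highly divisible by $p$.

\subsection*{A lower bound for $|\Theta|$}
Since $w_i\ge\kappa l$, each $\alpha$ on our list has $\alpha_i<N/\kappa<p^{\kappa l}$, and so $\alpha_ip^{-w_i}<\rho_i$. We claim that any $G\in\Qp[X]$ with lexicographically leading term $X^\alpha$ satisfies
\begin{equation}\label{remez}
|G(x)|\ge p^{-w\cdot\alpha}\quad\text{for some }x\in E.
\end{equation}
Write $G=G_1(X')X_1^{\alpha_1}+\cdots$, where $X'=(X_2,\ldots,X_n)$. By induction on the number of variables, there is $x'\in E[\rho_1]$ with $|G_1(x')|\ge\prod_{i\ge2}p^{-w_i\alpha_i}$. The points within distance $p^{-w_1}$ of a root of $G(\cdot,x')$ form a set of measure at most $\alpha_1p^{-w_1}<\rho_1$. So the fibre of $E$ over $x'$ contains a point $x_1$ outside this set, and factoring $G(\cdot,x')$ gives \eqref{remez}.

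We now choose the points one at a time. Let $\Theta_c$ be the upper left $c\times c$ minor, with $\Theta_0=1$. If $x(1),\ldots,x(c-1)$ have been chosen with $\Theta_{c-1}\ne0$, then $\Theta_c/\Theta_{c-1}$ is a polynomial in $x(c)$ with leading term $x(c)^{\alpha(c)}$, and we choose $x(c)$ by \eqref{remez}. In the end
\begin{equation}\label{lower}
{\rm ord}_p\,\Theta\ \le\ \sum_{c=1}^Uw\cdot\alpha(c)\ =\ U\Lambda-\sum_{\alpha\in\mathbb N^n}(\Lambda-w\cdot\alpha)_+.
\end{equation}

\subsection*{An upper bound for $|\Theta|$}
Regard $\tau_1,\ldots,\tau_M$ as variables, and in $\mathcal R=\Zp[[X,\tau]]$ put
\[
y_i=\partial_if+\tau_1\partial_ig_1+\cdots+\tau_M\partial_ig_M,\qquad1\le i\le n.
\]
These lie in the maximal ideal because $E$ is nonempty. The quotient of $\mathcal R$ by the ideal $(p,y,\tau)$ is $\mathbb F_p[[X]]/(\partial_1\bar f,\ldots,\partial_n\bar f)$, which is spanned by $\mu=\mu(f)$ monomials $e_1,\ldots,e_\mu$. Reducing repeatedly modulo this ideal and using the completeness of $\mathcal R$, we obtain expansions
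\[
X^\alpha=\sum_{i=1}^\mu\sum_{\beta\in\mathbb N^n}\sum_{\gamma\in\mathbb N^M}c^\alpha_{i\beta\gamma}\,e_i\,y^\beta\tau^\gamma,\qquad c^\alpha_{i\beta\gamma}\in\Zp.
\]
Evaluate these at $(x(a),\tau(a))$, where $\tau(a)\in(p^j\Zp)^M$ is supplied by the hypothesis. The series converge, and the value of $e_iy^\beta\tau^\gamma$ is divisible by $p^{l|\beta|+j|\gamma|}$ for every $a$.

Now expand $\Theta$ by linearity in each column. A term vanishes unless it uses $U$ distinct triples $(i,\beta,\gamma)$. Since $v\ge\Lambda-(\Lambda-v)_+$ for all $v$, it follows that
\begin{equation}\label{upper}
{\rm ord}_p\,\Theta\ \ge\ U\Lambda-\mu\sum_{\beta,\gamma}\bigl(\Lambda-l|\beta|-j|\gamma|\bigr)_+.
\end{equation}

\subsection*{Comparing the two bounds}
By \eqref{lower} and \eqref{upper},
\[
\sum_{\alpha\in\mathbb N^n}(\Lambda-w\cdot\alpha)_+\ \le\ \mu\sum_{\beta,\gamma}\bigl(\Lambda-l|\beta|-j|\gamma|\bigr)_+.
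\]
The left side is at least
\[
\int_{[0,\infty)^n}(\Lambda-w\cdot\xi)_+\,d\xi=\frac{(lN)^{n+1}}{(n+1)!\,w_1\cdots w_n}.
\]
On the right side, only those $\gamma$ with all entries less than $LN$ contribute. So the right side is at most
\[
\mu(LN)^M\,l\sum_{\beta\in\mathbb N^n}(N-|\beta|)_+=\mu(LN)^M\,l\binom{N+n}{n+1}\le\mu(LN)^M\,\frac{lN(N+n)^n}{(n+1)!}.
\]
Therefore
\[
w_1\cdots w_n\ \ge\ \frac1{\mu(LN)^M}\Bigl(\frac{lN}{N+n}\Bigr)^n.
\]
Since $\mu\le(d-1)^n$, this is \eqref{product}.

\end{document}
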